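\documentclass[twoside,a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newtheorem{ex}[equation]{Example}

\newcommand\dist{\operatorname{dist}}
\newcommand\tr{\operatorname{tr}}
\newcommand\Z{\mathbb Z}
\newcommand\PP{\mathbf P}
\newcommand\e{\varepsilon}
\newcommand\la{\lambda}
\newcommand\om{\omega}

\begin{document}

\title[Graphs close to the Moore bound]{Graphs close to the Moore bound and
horospheres in regular trees}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that, for every fixed $d\ge3$, the difference between the Moore bound
and the largest order of a graph of maximum degree $d$ and diameter $k$ tends
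to infinity with $k$. This answers a question asked by Bermond and Bollob\'as
in 1981. Likewise, the order of a smallest $d$-regular graph of girth $g$
exceeds the Moore bound by an amount which tends to infinity with $g$. The
proof starts from a geodesic spanning tree, and uses Busemann functions to
describe the sparse non-negative integer matrices which commute with the
adjacency matrix. This description determines the multiplicities of
eigenvalues precisely enough to contradict their invariance under Galois
conjugation.
\end{abstract}

\maketitle

{\footnotesize\tableofcontents}

\section*{Introduction}

In 1960 Alan Hoffman and Robert Singleton \cite{HS} took up a question of
Edward Moore. A graph of maximum degree $d$ and diameter $k$ has at most
$$
M(d,k)=1+d\,(1+q+\dots+q^{k-1})\;,\qquad q=d-1\;,
$$
vertices, this being the size of a ball of radius $k$ in the $d$-regular tree.
Moore wanted to know when equality is possible. In 1973 Damerell \cite{Da} and
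Bannai and Ito \cite{BI73} showed that it never is if $d\ge3$ and $k\ge3$. The
amount by which the order of a graph falls short of $M(d,k)$ is called its
\emph{defect}.

The same count shows that a $d$-regular graph of girth at least $g$ has at
least $M'(d,g)$ vertices, where
$$
M'(d,2k+1)=M(d,k)\;,\qquad M'(d,2k)=2\,(1+q+\dots+q^{k-1})\;.
$$
The surplus is called the \emph{excess}. The problems of minimizing the defect
and the excess are known as the \emph{degree--diameter problem} and the
\emph{cage problem}, see the surveys \cite{MS,EJ}.

In 1981 Bermond and Bollob\'as \cite{BB} asked whether for every $c$ there are
$d$ and $k$ such that all graphs of maximum degree $d$ and diameter $k$ have
defect at least $c$. We answer this question affirmatively, and show that any
$d\ge3$ and any sufficiently large $k$ will do.

\medskip

Fix $d\ge 3$. The main results are the following:

\begin{itemize}
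\item
The smallest defect of a graph of maximum degree at most $d$ and diameter at
most $k$ tends to infinity as $k\to\infty$ (Theorem~\ref{th:main}(i));
\item
The smallest excess of a $d$-regular graph of girth at least $g$ tends to
infinity as $g\to\infty$ (Theorem~\ref{th:main}(ii));
\item
On $d$-regular graphs of large girth, a symmetric non-negative integer matrix
with bounded row sums which commutes with the adjacency matrix $A$ behaves
spectrally as a polynomial in $A$ whose matrix coefficients are independent of
$A$ (Theorem~\ref{th:pencil}).
\end{itemize}

\medskip

The earlier results known to us concern either a few small values of the
defect and the excess, or graphs with additional structure. For $d\ge3$, defect
1 was excluded by Erd\H os, Fajtlowicz and Hoffman \cite{EFH}, Bannai and Ito
\cite{BI81}, and Kurosawa and Tsujii \cite{KT}; the paper \cite{BI81} also
treats excess 1. For cubic graphs of diameter at least 5, defects 2 and 4 were
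excluded in \cite{Jo,MP}. For large even girth, excess 0 is impossible by the
Feit--Higman theorem \cite{FH}, and excess 2 by a theorem of Biggs and Ito
\cite{BiI}. Delorme and Pineda-Villavicencio \cite{DP} studied the case when
the matrix $E$ introduced below is the adjacency matrix of a single cycle.

Unboundedness was known within the class of vertex-transitive graphs, for the
excess by Biggs \cite{Bi}, and for the defect by Exoo, Jajcay, Ma\v caj and
\v Sir\'a\v n \cite{EJMS}. For general graphs, Filipovski and Jajcay \cite{FJ}
showed that a negative answer to the question of Bermond and Bollob\'as would
produce Ramanujan graphs of every degree.

\medskip

Our point of view comes from the work of Grigorchuk, Kaimanovich and Nagnibeda
\cite{GKN} on infinite Schreier graphs of free groups. They measure how far
such a graph is from a tree by the edges lying outside a \emph{geodesic
spanning tree}. They then study these edges from the boundary of the covering
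tree, by following a uniformly random ray without backtracking and recording
the values of its \emph{Busemann function}.

We use both steps. Their count of the edges outside the spanning tree becomes a
formula for the defect (Proposition~\ref{pr:tree}). It shows that a graph of
bounded defect has large girth. The pairs of vertices responsible for the
defect or the excess are recorded by a non-negative integer matrix $E$, which
has bounded row sums and commutes with $A$. We look at the way in which a row
of $E^2$ is distributed among the horospheres of a random ray, and find that
this distribution almost never changes along the ray (Lemma~\ref{lem:horo}).
It follows that $E$ is locally a sum of isomorphisms of trees composed with
polynomials in $A$.

The rest of the proof is arithmetical. The spectrum of $A$ lies in about $k$
exponentially short clusters. If all the eigenvalues have multiplicity
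$o(n/k)$, where $n$ is the number of vertices, then the clusters contain too
many close pairs of algebraic integers (Proposition~\ref{pr:lower}). Otherwise
the structure of $E$ provides many eigenvalues whose multiplicities are
asymptotically proportional to the Kesten--McKay density. Those with the
largest multiplicities form a Galois invariant set concentrated near zero,
which is impossible (Theorem~\ref{th:none}).

Several ingredients are classical. The matrix $E$ and the comparison of the
multiplicities of conjugate eigenvalues appear throughout the literature
quoted above, and such a comparison also underlies the proof of the
Bannai--Ito conjecture \cite{BDKM}. The use of discriminants goes back to
Schur \cite{Sch}. The estimate for small eigenvalues of an integer matrix is
L\"uck's \cite{Lu}, and bounding multiplicities by positive trigonometric
kernels is a standard device in the study of Hecke eigenvalues.
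Lemma~\ref{lem:radial} is an elementary relative of Pytlik's theorem \cite{Py}
that the radial subalgebra of a free group factor is maximal abelian.

\medskip

We close with what is left open. Our proof uses compactness and gives no rate
at which the defect and the excess grow. In particular, we do not decide
whether the largest order of a graph of degree $d$ and diameter $k$ is
$o(M(d,k))$ for fixed $d$. Nor do we treat the case when the diameter is fixed
and the degree grows.

\section{Spanning trees and the defect matrix}\label{sec:defect}

In this Section we translate boundedness of the defect or of the excess into a
matrix identity, and use it to locate the spectrum.

The degree $d=q+1\ge3$ is fixed throughout. We work with sequences of finite
graphs $X$ and omit the index. The order of $X$ is denoted by $n$, its
adjacency matrix by $A$, and the all-ones matrix by $J$. The symbols $o(\cdot)$
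and $O(\cdot)$ refer to the sequence, and $C$ denotes constants which do not
depend on its member. Spectral measures of matrices are normalized to have
mass 1, and convergence of measures is weak convergence.

\subsection{Paths without backtracking}

Define monic integer polynomials by $H_{-2}=H_{-1}=0$, $H_0=1$ and
$H_{j+1}=tH_j-qH_{j-1}$ for $j\ge0$, and put $F_j=H_j-H_{j-2}$. In a
$d$-regular graph the entry $F_j(A)(u,v)$ is the number of paths without
backtracking of length $j$ from $u$ to $v$. We parameterize the interval
$I=[-2\sqrt q,2\sqrt q]$ by $t=2\sqrt q\cos\theta$, $0\le\theta\le\pi$. Then
\begin{equation}\label{eq:cheb}
H_j(t)=q^{j/2}\,\frac{\sin(j+1)\theta}{\sin\theta}\;,\qquad
H_j(t)-qH_{j-2}(t)=2q^{j/2}\cos j\theta\quad(j\ge1)\;.
\end{equation}

Let $\alpha$ be the image of $d\theta/\pi$ on $I$. The \emph{Kesten--McKay
measure} is the probability measure $\kappa=f\alpha$ with the density
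$$
f(t)=\frac{2q(q+1)\sin^2\theta}{(q-1)^2+4q\sin^2\theta}\;.
$$
The function $f$ is even and strictly decreasing in $|t|$. One has
$\int F_j\,d\kappa=0$ for $j\ge1$. If the girth of the $d$-regular graphs $X$
tends to infinity, then the spectral measures $\kappa^X$ of $A$ converge to
$\kappa$ \cite{Ke,Mc}.

The interval $I$ has logarithmic capacity $\sqrt q$ and equilibrium measure
$\alpha$. Therefore (see \cite{Ra}), for all $z\in\mathbb C$,
\begin{equation}\label{eq:cap}
\int\log|t-z|\,d\alpha(t)\ge\log\sqrt q\;,\qquad
\iint\log|t-t'|\,d\kappa(t)\,d\kappa(t')\le\log\sqrt q\;.
\end{equation}

\subsection{Geodesic spanning trees}

A spanning tree of $X$ with root $o$ is \emph{geodesic} if it preserves the
distances from $o$. Let $S^j$ be the sphere of radius $j$ about $o$, and let
$\gamma_j$ be the number of oriented edges which start in $S^j$ and do not
belong to the tree. The following is a finite version of the computation in
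\cite[Section 4.3]{GKN}.

\begin{prop}\label{pr:tree}
If $X$ is $d$-regular and has diameter at most $k$, then
$$
M(d,k)-n=\sum_{j=0}^{k-1}\gamma_j\,(1+q+\dots+q^{k-1-j})\;.
$$
In particular, if the defect is bounded, then the girth is at least $2k-O(1)$.
\end{prop}

\begin{proof}
Counting children in the spanning tree gives $|S^1|=d-\gamma_0$ and
$|S^{j+1}|=q|S^j|-\gamma_j$ for $j\ge1$. Solve this recursion and sum over the
spheres. For the second claim, choose $o$ on a cycle of length $g$. Some edge
of this cycle is not in the tree, so that $\gamma_j>0$ for some $j\le g/2$.
Either $j\ge k$, or the defect is at least $q^{k-1-j}$.
\end{proof}

\subsection{Near-extremal sequences}

\begin{defn}\label{def:near}
A sequence of connected $d$-regular graphs $X$, together with integers
$k\to\infty$, is \emph{near-extremal} if the following conditions hold.
\begin{itemize}
\item[(i)]
The girth tends to infinity, and $C^{-1}q^k\le n\le Cq^k$.
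\item[(ii)]
The entries of $H_j(A)$ are at most $C(1+q^{j-k})$ for all $j\ge0$.
\item[(iii)]
There is a symmetric matrix $E$ with non-negative integer entries and bounded
row sums such that $E\mp Q(A)$ is a multiple of $J$. Here $Q$ is either
$H_k+H_{k-1}$ or $(t+d)H_{k-1}$, and the choices of $Q$ and of the sign are
the same throughout the sequence.
\end{itemize}
\end{defn}

\begin{prop}\label{pr:near}
If the smallest defect does not tend to infinity with the diameter, or the
smallest excess does not tend to infinity with the girth, then there is a
near-extremal sequence.
\end{prop}

\begin{proof}
Consider first graphs of diameter at most $k$ and bounded defect. They are
$d$-regular for large $k$, because a vertex of smaller degree forces the defect
to be at least $q^{k-1}$. Their girth tends to infinity by
Proposition~\ref{pr:tree}. The polynomial $Q=H_k+H_{k-1}$ equals
$F_0+\dots+F_k$. Hence $E=Q(A)-J$ is non-negative, and its row sums are equal
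to the defect.

Graphs of bounded excess and large girth are connected, since every component
satisfies the Moore bound. If the girth is at least $2k+1$, take the same $Q$.
Then $E=J-Q(A)$ is non-negative, and its row sums are equal to the excess.

If the girth is at least $2k$, consider an edge $uv$. The sum of the rows $u$
and $v$ of $H_{k-1}(A)$ is the indicator of the set of the $M'(d,2k)$ vertices
within distance $k-1$ of $\{u,v\}$. Summing over the neighbours $v$ of $u$, we
see that $E=dJ-(A+d)H_{k-1}(A)$ is non-negative, and that its row sums are $d$
times the excess.

In all three cases the entries of $H_j(A)$ are uniformly bounded for $j<k$.
For $j\ge k$, split a path of length $j$ into its last $k-1$ steps and the
rest. This shows that the entries of $F_j(A)$ are $O(q^{j-k})$, and (ii)
follows.
\end{proof}

In a near-extremal sequence $E$ commutes with $A$. On the eigenspace of an
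eigenvalue $\la\ne d$ of $A$ it acts as the scalar
$$
\mu(\la)=\pm Q(\la)\;,\qquad\text{so that}\qquad |Q(\la)|\le C\;.
$$
We write $m(\la)$ for the multiplicity of $\la$. The eigenvalues are algebraic
integers, and conjugate eigenvalues have the same multiplicity.

\subsection{Location of the spectrum}

\begin{prop}\label{pr:clusters}
In a near-extremal sequence, the eigenvalues of $A$ outside $I$ have bounded
total multiplicity. The eigenvalues in $I$ can be partitioned into
\emph{clusters} of diameter $O(q^{-k/2})$ in such a way that every interval
$I'\subset I$ meets at most $k\alpha(I')+3$ clusters.
\end{prop}

\begin{proof}
For $\la\notin I$ write $|\la|=r+q/r$ with $r>\sqrt q$. Then
$|H_j(\la)|=\sum_{i=0}^j r^{j-i}(q/r)^i$, whence
$|H_j(\la)|\ge r|H_{j-1}(\la)|\ge r^j$. If $Q=H_k+H_{k-1}$, then
$|Q(\la)|\ge(\sqrt q-1)q^{(k-1)/2}$, and for large $k$ the only eigenvalue
outside $I$ is $d$.

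If $Q=(t+d)H_{k-1}$, then any other eigenvalue outside $I$ satisfies
$|\la+d|=O(q^{-k/2})$. Hence $r=q-O(q^{-k/2})$ and $|H_{k-1}(\la)|\ge q^k/C$.
On the other hand, $\tr H_{k-1}(A)^2=O(n^2)=O(q^{2k})$ by conditions (i) and
(ii). So these eigenvalues have bounded total multiplicity.

Now let $\la=2\sqrt q\cos\theta$ be an eigenvalue. By \eqref{eq:cheb}, the
inequality $|Q(\la)|\le C$ implies
$$
\bigl|\sin\bigl(k\theta+\varphi(\theta)\bigr)\bigr|=O(q^{-k/2})\;,
$$
where $\varphi(\theta)=\arg(e^{i\theta}+q^{-1/2})$ for the first choice of $Q$,
and $\varphi=0$ for the second. In both cases $\varphi$ is non-decreasing with
values in $[0,\pi]$. It remains to group the eigenvalues according to the
multiple of $\pi$ nearest to $k\theta+\varphi(\theta)$.
\end{proof}

\section{Matrices commuting with the adjacency matrix}\label{sec:commute}

The purpose of this Section is to describe the matrix $E$
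(Theorem~\ref{th:pencil}). Here $X$ is an arbitrary sequence of finite
$d$-regular graphs whose girth $g$ tends to infinity.

\subsection{Horospheres and entries near the diagonal}

\begin{lem}\label{lem:horo}
Let $\Delta\ge1$, and let $L$ be matrices with non-negative integer entries and
row sums at most $\Delta$. Suppose that $AL-LA$ has $o(n)$ non-zero rows. If
$r$ is fixed and $q^r>\Delta$, then there are only $o(n)$ pairs $(u,v)$ with
$\dist(u,v)=r$ and $L(u,v)>0$.
\end{lem}

\begin{proof}
The matrix $L$ has at most $\Delta n$ non-zero entries. So we can choose an
integer $\rho\in[g/20,g/10]$ such that only $o(n)$ of them correspond to pairs
at distance $\rho$ or $\rho+1$. Let $L'$ be obtained from $L$ by deleting the
entries at distance greater than $\rho$. Then $AL'-L'A$ also has $o(n)$
non-zero rows.

Let $\om=(v_0,v_1,\dots)$ be a random ray without backtracking, with a
uniformly distributed initial vertex and uniformly distributed steps. Its law
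$\PP$ is invariant under the shift $\sigma$. The operator
$U\psi=\psi\circ\sigma$ is an isometry of $L^2(\PP)$, and $U^*$ is the
averaging over the $q$ preimages of a ray.

The ball of radius $4\rho$ about $v_0$ is a tree. For $\dist(v_0,v)\le\rho+2$
define the \emph{Busemann function}
$$
b_\om(v)=\dist(v,v_{2\rho})-2\rho\;.
$$
Its level sets are the \emph{horospheres} of $\om$. For $|z|=1$ put
$$
\psi(\om)=\psi_z(\om)=\sum_v L'(v_0,v)\,z^{b_\om(v)}\;.
$$
The coefficients of this Laurent polynomial in $z$ are the masses which the row
$v_0$ of $L'$ gives to the horospheres.

The function $z^{b_\om}$ satisfies the equation
$Az^{b_\om}=(z^{-1}+qz)z^{b_\om}$ on the ball of radius $\rho$ about $v_0$. On
the ball of radius $\rho+1$ one has $b_\om=b_{\sigma\om}-1$, and
$b_\om=b_{\om'}+1$ whenever $\sigma\om'=\om$. Apply the row $v_0$ of $AL'-L'A$
to $z^{b_\om}$. If this row vanishes, which happens with probability $1-o(1)$,
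we obtain
$$
z^{-1}(U\psi-\psi)(\om)+qz\,(U^*\psi-\psi)(\om)=0\;.
$$
Take the scalar product with the bounded function $\psi$, and put
$\zeta=\langle U\psi-\psi,\psi\rangle$. Then $z^{-1}\zeta+qz\bar\zeta=o(1)$
uniformly in $z$. Since $q>1$, it follows that $\zeta=o(1)$, whence
$$
\|U\psi-\psi\|^2=-2\operatorname{Re}\zeta=o(1)\;.
$$
Integrate over the unit circle. As the coefficients are integers, Parseval's
identity shows that the Laurent polynomials of $\om$ and of $\sigma\om$
coincide with probability $1-o(1)$.

Let $\mathcal E$ be the event that the coefficient of $z^{-r}$ is non-zero. For
every fixed $N$ we now have
$$
\PP(\mathcal E)\le
\PP\Bigl(\bigcap_{j=0}^{N-1}\sigma^{-jr}\mathcal E\Bigr)+o(1)\;.
$$
If $b_\om(v)=-r$, then the first $r$ steps of $\om$ follow the geodesic from
$v_0$ to $v$. Thus, on $\sigma^{-jr}\mathcal E$ the path
$v_{jr},\dots,v_{(j+1)r}$ is one of at most $\Delta$ paths determined by
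$v_{jr}$. Given $v_0,\dots,v_{jr}$, the latter has probability at most
$\Delta q^{-r}$. Therefore $\PP(\mathcal E)\le(\Delta q^{-r})^N+o(1)$ for all
$N$, and $\PP(\mathcal E)=o(1)$.

Finally, for each pair $(u,v)$ as in the statement, the event
$\{v_0=u,\ v_r=v\}$ is contained in $\mathcal E$ and has probability
$1/(ndq^{r-1})$. These events are disjoint, and the claim follows.
\end{proof}

\subsection{Intertwiners between trees}

A matrix indexed by the vertices of a tree is \emph{radial} if its entries
depend only on the distance. We write $A$ for the adjacency matrix of any of
the trees under consideration.

\begin{lem}\label{lem:radial}
Let $L$ be a matrix on the $d$-regular tree which commutes with $A$ and
vanishes on the pairs at distance greater than $r$. Then $L$ is radial.
\end{lem}

\begin{proof}
For a path without backtracking $v_0,\dots,v_{r+1}$, comparing the entries
$(v_0,v_{r+1})$ of $AL$ and $LA$ gives $L(v_1,v_{r+1})=L(v_0,v_r)$. Since
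$d\ge3$, any oriented path of length $r$ can be moved to any other one by
sliding it forwards and backwards. Hence $L$ is constant on the pairs at
distance $r$. Subtract the corresponding multiple of $F_r(A)$ and use
induction.
\end{proof}

\begin{prop}\label{pr:inter}
Let $T,T'$ be $d$-regular trees, and let $K\ne0$ be a non-negative matrix on
$T\times T'$ with $AK=KA$. Suppose that the support of each row and of each
column of $K$ has diameter at most $D$. Then there are an isomorphism
$\tau:T\to T'$ and numbers $p_j\ge0$, vanishing for $j>D$, such that
$$
K(u,v)=p_{\dist(\tau u,\,v)}\;.
$$
The vertex $\tau u$ is the centre of the support $Y_u$ of the row $u$.
\end{prop}

\begin{proof}
The matrix $KK^*$ is radial by Lemma~\ref{lem:radial}. Its diagonal is
positive, so all the sets $Y_u$ are non-empty. Let $D_0$ be the largest
distance at which $KK^*$ is positive. We have
$$
KF_j(A)K^*=F_j(A)KK^*\;.
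$$
The entry $(u,u')$ of the left-hand side is positive if and only if there are
points of $Y_u$ and $Y_{u'}$ at distance $j$. The largest $j$ for which the
same entry of the right-hand side is positive is $\dist(u,u')+D_0$. Thus,
\begin{equation}\label{eq:maxdist}
\max\{\dist(v,v'):v\in Y_u,\ v'\in Y_{u'}\}=\dist(u,u')+D_0\;.
\end{equation}

In particular, each $Y_u$ has diameter $D_0$. Let $\tau u$ be its centre, i.e.,
the midpoint of a diametral pair in the metric tree $T'$. The set $Y_u$ lies in
the ball of radius $D_0/2$ about $\tau u$. If $D_0>0$, it meets the boundary of
this ball in at least two directions from $\tau u$. Hence the left-hand side of
\eqref{eq:maxdist} equals $\dist(\tau u,\tau u')+D_0$, and $\tau$ preserves
distances.

The images of the neighbours of $u$ lie in $d\ge3$ different directions from
$\tau u$, so that $\tau u$ is a vertex. Therefore $\tau$ is an isomorphism. Now
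apply Lemma~\ref{lem:radial} to the matrix $K(u,\tau u')$.
\end{proof}

\subsection{The matrix pencil}

If symmetric matrices $A$ and $E$ commute, their \emph{joint spectral measure}
$\nu^X$ is the probability measure on the plane with the moments
$\int t^iy^l\,d\nu^X=\frac1n\tr(A^iE^l)$.

\begin{thm}\label{th:pencil}
Let $E$ be symmetric matrices with non-negative integer entries and bounded row
sums which commute with $A$. Then there are a number $D$ and symmetric integer
matrices $K_0,\dots,K_D$ of bounded norm such that, along a subsequence:
\begin{itemize}
\item[(i)]
For every real $t$ the spectral measures of the matrices
$$
E(t)=\sum_{j=0}^D F_j(t)K_j
$$
converge to a measure $\nu_t$ whose moments are polynomials in $t$.
\item[(ii)]
The measures $\nu^X$ converge to
$\nu=\int\delta_t\otimes\nu_t\,d\kappa(t)$.
\end{itemize}
\end{thm}

\begin{proof}
Let $\Delta\ge1$ bound the row sums of $E$, and choose $D$ with
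$q^{D+1}>\Delta^2$. In this proof \emph{neighbourhoods} are taken in the graph
of bounded degree obtained by adding to $X$ the pairs with $E(u,v)>0$, and
their isomorphisms are required to preserve both $A$ and $E$. The symbol
$\dist$ still refers to the edges of $A$ only.

\smallskip

\emph{Local models.} A \emph{model} is a disjoint union of $d$-regular trees
together with a symmetric non-negative integer matrix $E$ such that:
\begin{itemize}
\item
$E$ commutes with $A$ and has row sums at most $\Delta$;
\item
if $v,v'$ lie in the same tree and $E^2(v,v')>0$, then $\dist(v,v')\le D$.
\end{itemize}
We claim that, for every fixed $\rho$, the $\rho$-neighbourhoods of all but
$o(n)$ vertices of $X$ occur in models.

Indeed, apply Lemma~\ref{lem:horo} to $E^2$. If $\rho'\to\infty$ slowly enough,
then for all but $o(n)$ vertices $u$ the $\rho'$-neighbourhood of $u$ contains
no pair with $E^2(v,v')>0$ and $D<\dist(v,v')\le\rho'$. Every local limit of
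the graphs $X$ rooted at such vertices is a model. The claim follows by
compactness.

\smallskip

\emph{The matrices $K_j$.} In a model, every non-zero block
$E|_{T\times T'}$ corresponding to a pair of trees satisfies the hypotheses of
Proposition~\ref{pr:inter}. It is therefore described by an isomorphism $\tau$
and non-negative integers $p_j$. Define the corresponding block of $K_j$ by
$K_j(u,\tau u)=p_j$, the other entries being zero. The matrices $K_j$ are
symmetric and have row sums at most $\Delta$. They satisfy
\begin{equation}\label{eq:dec}
AK_j=K_jA\;,\qquad E=\sum_{j=0}^D K_jF_j(A)\;.
\end{equation}

The row $u$ of $K_j$ is given by a local rule: split the support of the row $u$
of $E$ into classes by the relation $\dist\le D$, and for each class read off
its centre and the numbers $p_j$. On $X$ define $K_j(u,v)$ by this rule if the
$(3D+3)$-neighbourhoods of both $u$ and $v$ occur in models, and put
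$K_j(u,v)=0$ otherwise. These matrices are again symmetric and non-negative,
with row sums at most $\Delta$. The identities \eqref{eq:dec} hold on $X$ in
all but $o(n)$ rows.

\smallskip

\emph{Independence from $A$.} Let $W=K_{j_1}\cdots K_{j_l}$ be a fixed word,
possibly empty. We claim that
\begin{equation}\label{eq:indep}
\tr\bigl(WF_i(A)\bigr)=o(n)\qquad\text{for every fixed } i\ge1\;.
\end{equation}
In a model, each block of $W$ is a non-negative combination of isomorphisms of
trees. So, if $W(u,v)>0$ and $\dist(u,v)=i$, then there is an automorphism
$\tau$ of the tree containing $u$ such that $\tau u=v$ and $W(u',\tau u')>0$
for all $u'$ in this tree. Since $d\ge3$, the vertex $u$ has a neighbour $u'$
such that neither $u'$ nor $\tau u'$ lies on the segment $[u,\tau u]$. Then
$\dist(u',\tau u')=i+2$. By induction, for every $N$ there is $u'$ at distance
$N$ from $u$ with $\dist(u',\tau u')=i+2N$.

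Fix $N$ with $q^{i+2N}>\Delta^l$. By Lemma~\ref{lem:horo}, on $X$ the matrix
$W$ has only $o(n)$ non-zero entries at distance $i+2N$. Consequently it has
only $o(n)$ non-zero entries at distance $i$, which proves \eqref{eq:indep}.

Expand an arbitrary polynomial $\Psi$ in the basis $F_i$. By \eqref{eq:indep},
$$
\frac1n\tr\bigl(W\Psi(A)\bigr)=\frac1n\tr W\cdot\int\Psi\,d\kappa+o(1)\;.
$$
Together with \eqref{eq:dec}, this gives
$$
\frac1n\tr\bigl(E^l\,\Psi(A)\bigr)
=\int\frac1n\tr\bigl(E(t)^l\bigr)\,\Psi(t)\,d\kappa(t)+o(1)\;.
$$
Pass to a subsequence along which $\frac1n\tr W$ converges for every word $W$.
As all the matrices have bounded norms, convergence of moments yields (i) and
(ii).
\end{proof}

\section{Atoms of the limit measures}\label{sec:atoms}

We keep the setting of Theorem~\ref{th:pencil}. In this Section we use
integrality to show that the mass of the largest atom of $\nu_t$ is the same
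for almost all $t$, and that an atom of this mass moves along an algebraic
curve.

\subsection{Generic multiplicities}

Factor the characteristic polynomial of the pencil as
$$
\det\bigl(y-E(t)\bigr)=\prod_i R_i(t,y)^{e_i}\;,
$$
where the $R_i\in\Z[t,y]$ are distinct, irreducible and monic in $y$. For all
but finitely many $t$, the multiplicities of the eigenvalues of $E(t)$ are the
numbers $e_i$. Passing to a subsequence, we may assume that
$$
\frac1n\max_i e_i\to c\in[0,1]\;.
$$
Let $a(t)$ be the largest mass of an atom of $\nu_t$, and $a(t)=0$ if there are
no atoms. Since $\nu_t$ depends continuously on $t$, the function $a$ is upper
semicontinuous.

\begin{thm}\label{th:atoms}
\hfill
\begin{itemize}
\item[(i)]
$a(t)\le c$ for $\alpha$-almost every $t\in I$.
\item[(ii)]
If $c>0$, then there is a polynomial $R\in\Z[t,y]$, monic of degree $h\ge1$ in
$y$, such that $\nu_t\{y:R(t,y)=0\}\ge hc$ for all but finitely many $t\in I$.
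\end{itemize}
\end{thm}

\begin{proof}
(i) Let $\mathcal D(t)$ be the product of the discriminants of the $R_i$ raised
to the powers $e_i^2$, and of the resultants of the ordered pairs $R_i,R_j$
with $i\ne j$ raised to the powers $e_ie_j$, all taken with respect to $y$.
This is a non-zero element of $\Z[t]$. By \eqref{eq:cap},
$$
\int\log|\mathcal D(t)|\,d\alpha(t)\ge0\;.
$$

List the eigenvalues of $E(t)$ with multiplicities as $y_1,\dots,y_n$. For all
but finitely many $t$, the number $|\mathcal D(t)|$ is the product of the
non-zero differences $|y_i-y_j|$ over all ordered pairs. For $0<\e<1$, let
$\pi_\e(t)$ be the proportion of pairs with $0<|y_i-y_j|<\e$. The eigenvalues
are bounded for $t\in I$, so that
$$
\int\pi_\e(t)\,d\alpha(t)\le\frac C{\log(1/\e)}\;.
$$

Suppose that $a(t)>c$, and that $t$ is outside the countable set of values
which are exceptional for some member of the sequence. An open interval of
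length $\e$ about the largest atom contains at least $(a(t)-o(1))n$
eigenvalues, and each of them has multiplicity at most $(c+o(1))n$. Hence
$\liminf\pi_\e(t)\ge a(t)(a(t)-c)$. By Fatou's lemma,
$$
\int a(t)\,\bigl(a(t)-c\bigr)_+\,d\alpha(t)\le\frac C{\log(1/\e)}\;.
$$
Now let $\e\to0$.

(ii) A factor $R_i$ with the largest exponent has degree at most $1/c+o(1)$ in
$y$. For complex $t$ its roots are bounded by $\|E(t)\|\le C(1+|t|)^D$.
Therefore its coefficients, as polynomials in $t$, have bounded degrees and
bounded integer coefficients. So the same polynomial $R$ is such a factor along
a subsequence. For all but finitely many real $t$ it has $h=\deg_yR$ distinct
roots. Each of them is an eigenvalue of $E(t)$ of multiplicity at least
$(c-o(1))n$, and hence an atom of $\nu_t$ of mass at least $c$.
\end{proof}

\subsection{Eigenvalues lying exactly on a curve}

The next statement is L\"uck's approximation argument \cite{Lu}.

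\begin{prop}\label{pr:luck}
For any $R\in\Z[t,y]$ the restrictions of $\nu^X$ to the set $\{R=0\}$ converge
to the restriction of $\nu$ to this set.
\end{prop}

\begin{proof}
The matrix $R(A,E)$ is symmetric, integral and of bounded norm. The product of
its non-zero eigenvalues is a non-zero integer, so that
$$
\nu^X\{0<|R|<\e\}\le\frac C{\log(1/\e)}\;.
$$
Since the set $\{|R|<\e\}$ is open, it follows that
$\liminf\nu^X\{R=0\}\ge\nu\{R=0\}$. On the other hand, any limit of the
restrictions is dominated by $\nu$ and is supported on the closed set
$\{R=0\}$.
\end{proof}

\section{Multiplicities of eigenvalues}\label{sec:mult}

In this Section we prove that near-extremal sequences do not exist. Suppose
that one does. Pass to a subsequence to which the results of
Sections~\ref{sec:commute} and~\ref{sec:atoms} apply, and keep the notation
$\nu_t$, $a(t)$ and $c$. Define the \emph{normalized multiplicity} of an
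eigenvalue $\la$ of $A$ by
$$
s(\la)=\frac{k\,m(\la)}n\;.
$$
Sums over $\la$ below run over distinct eigenvalues.

\subsection{An upper bound}

\begin{prop}\label{pr:upper}
Let $\Phi$ be a polynomial which is non-negative on $\mathbb R$. Then,
uniformly over the eigenvalues $\la\in I$,
$$
s(\la)\,\Phi\bigl(\mu(\la)\bigr)\le f(\la)\int\Phi\,d\nu_\la+o(1)\;.
$$
\end{prop}

\begin{proof}
Write the eigenvalues in $I$ as $\la=2\sqrt q\cos\theta_\la$, and put
$$
w_j=\frac1n\sum_{\la\in I}m(\la)\,\Phi\bigl(\mu(\la)\bigr)\cos j\theta_\la\;.
$$
The absolute row sums of $\Phi(E)$ are bounded. By condition (ii) of
Definition~\ref{def:near},
$$
\frac1n\Bigl|\tr\Bigl(\Phi(E)\bigl(H_j(A)-qH_{j-2}(A)\bigr)\Bigr)\Bigr|
\le C(1+q^{j-k})\;.
$$
The eigenvalues outside $I$ have bounded total multiplicity and modulus at most
$d$. Hence they contribute $O(q^j/n)=O(q^{j-k})$ to this normalized trace. In
view of \eqref{eq:cheb},
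\begin{equation}\label{eq:coeff}
|w_j|\le C\bigl(q^{-j/2}+q^{j/2-k}\bigr)\qquad(j\ge0)\;.
\end{equation}

The function $\Xi(t)=f(t)\int\Phi\,d\nu_t$ is continuous. By
Theorem~\ref{th:pencil}, $w_j\to\int\Xi\cos j\theta\,d\alpha$ for each fixed
$j$. Take $N=2k-2\lfloor\sqrt k\rfloor$. By \eqref{eq:coeff} the limits decay
exponentially in $j$, and
\begin{equation}\label{eq:fejer}
\sum_{|j|<N}\Bigl(1-\frac{|j|}N\Bigr)\,w_{|j|}\cos j\theta
\longrightarrow\Xi(2\sqrt q\cos\theta)
\end{equation}
uniformly in $\theta$. The left-hand side is equal to
$$
\frac1{2n}\sum_{\la\in I}m(\la)\,\Phi\bigl(\mu(\la)\bigr)
\bigl(\Lambda_N(\theta-\theta_\la)+\Lambda_N(\theta+\theta_\la)\bigr)\;,
$$
where $\Lambda_N$ is the Fej\'er kernel. This kernel is non-negative, and
$\Lambda_N(0)=N\sim2k$. Put $\theta=\theta_\la$ in \eqref{eq:fejer} and keep
only the corresponding term.
\end{proof}

Taking $\Phi=1$, we see that the numbers $s(\la)$ are bounded. After passing to
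a further subsequence, the probability measures
$$
\beta^X=\frac1n\sum_\la m(\la)\,\delta_{(\la,\,s(\la))}
$$
converge to a measure $\beta$ on the $(t,s)$-plane. Its projection to the
$t$-axis is $\kappa$.

\begin{cor}\label{cor:upper}
For $\beta$-almost every $(t,s)$ one has $s\le cf(t)$.
\end{cor}

\begin{proof}
A point $(t,s)$ of the support of $\beta$ is a limit of points $(\la,s(\la))$
with $\la\in I$. Along a subsequence, $\mu(\la)$ converges to some $y_0$. Apply
Proposition~\ref{pr:upper} to $\Phi(y)=(1-(y-y_0)^2/C^2)^{2l}$, where $C$ is
large enough, and let $l\to\infty$. This gives
$s\le f(t)\,\nu_t\{y_0\}\le f(t)a(t)$. Now use Theorem~\ref{th:atoms}(i) and
the absolute continuity of $\kappa$ with respect to $\alpha$.
\end{proof}

\subsection{A lower bound}

\begin{prop}\label{pr:lower}
The number $c$ is positive.
\end{prop}

\begin{proof}
Let
$$
\Pi=\frac1{n^2}\sum m(\la)\,m(\la')\;,
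$$
where the sum is taken over the ordered pairs of distinct eigenvalues from the
same cluster (see Proposition~\ref{pr:clusters}). We estimate $k\Pi$ from both
sides.

The product $\prod_{\la\ne\la'}(\la-\la')^{m(\la)m(\la')}$ over all ordered
pairs of distinct eigenvalues is a non-zero algebraic integer. It is invariant
under Galois conjugation, so its modulus is at least 1. Fix $\ell>0$, and put
$\log_\ell=\max(\log,-\ell)$. For distinct $\la,\la'$ from the same cluster,
$$
\log|\la-\la'|\le\log_\ell|\la-\la'|+\ell+C-\frac k2\log q\;.
$$
Moreover, $n^{-2}\sum_\la m(\la)^2=O(1/k)$. Consequently,
$$
0\le\iint\log_\ell|t-t'|\,d\kappa^X(t)\,d\kappa^X(t')+o(1)
-\Bigl(\frac k2\log q-\ell-C\Bigr)\Pi\;.
$$
Pass to the limit, and then let $\ell\to\infty$. By \eqref{eq:cap},
\begin{equation}\label{eq:Pi}
\limsup k\Pi\le1\;.
\end{equation}

For the opposite estimate, let $m_1,m_2,\dots$ be the total multiplicities of
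the clusters. Take a finite partition of $I$ into intervals $I'$ of positive
length. By Proposition~\ref{pr:clusters} and the Cauchy--Schwarz inequality,
$$
\frac k{n^2}\sum_j m_j^2\ge
\sum_{I'}\frac{k\,\kappa^X(I')^2}{k\alpha(I')+3}
\longrightarrow\sum_{I'}\frac{\kappa(I')^2}{\alpha(I')}\;.
$$
As the partition is refined, the last sum tends to $\int f^2d\alpha$. On the
other hand, by Corollary~\ref{cor:upper},
$$
\frac k{n^2}\sum_\la m(\la)^2=\int s\,d\beta^X\longrightarrow
\int s\,d\beta\le c\int f^2\,d\alpha\;.
$$
Subtracting, we find that $\liminf k\Pi\ge(1-c)\int f^2d\alpha$. The
probability density $f$ is not constant, so that $\int f^2d\alpha>1$. In view
of \eqref{eq:Pi}, this forces $c>0$.
\end{proof}

\subsection{Unboundedness of the defect and of the excess}

\begin{thm}\label{th:none}
There are no near-extremal sequences.
\end{thm}

\begin{proof}
Since $c>0$, Theorem~\ref{th:atoms}(ii) provides a polynomial $R$, monic of
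degree $h$ in $y$. Let $Z$ be the set of the eigenvalues $\la\ne d$ of $A$ with
$R(\la,\mu(\la))=0$. This set is invariant under Galois conjugation. For large
$k$ the polynomial $R(t,\pm Q(t))$ has degree $hk$, so that $|Z|\le hk$.
Passing to a subsequence, we may assume that the measures
$$
\eta^X=\frac1k\sum_{\la\in Z}\delta_{(\la,\,s(\la))}
$$
converge to a measure $\eta$, whose total mass is at most $h$.

The measure $s\,\eta^X$ is the part of $\beta^X$ corresponding to $Z$. Hence
$s\,\eta\le\beta$, and by Corollary~\ref{cor:upper} the inequality $s\le cf(t)$
holds almost everywhere with respect to $s\,\eta$. The projection of
$s\,\eta^X$ to the $t$-axis coincides with that of $\nu^X|_{\{R=0\}}$, except
for a possible atom of mass $1/n$ at $d$. By Proposition~\ref{pr:luck} and
Theorem~\ref{th:atoms}(ii), the projection of $s\,\eta$ is therefore at least
$hc\,\kappa$. Thus,
$$
h\ge\eta(\mathbb R^2)\ge\int\frac s{cf(t)}\,d\eta
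\ge\int\frac{hc}{cf(t)}\,d\kappa(t)=h\;.
$$
All these inequalities must be equalities. It follows that $\eta$ is
concentrated on the graph $s=cf(t)$, and that its projection to the $t$-axis is
$h\alpha$.

Consider now the set
$$
Z_0=\bigl\{\la\in Z:\ \la\ne0,\ s(\la)>cf(\tfrac12)\bigr\}\;.
$$
Conjugate eigenvalues have equal multiplicities, so $Z_0$ is invariant under
Galois conjugation. Therefore
\begin{equation}\label{eq:norm}
\prod_{\la\in Z_0}|\la|\ge1\;.
\end{equation}
The line $s=cf(\frac12)$ is $\eta$-negligible, and $f$ is strictly decreasing
in $|t|$. Hence the measures $\frac1k\sum_{\la\in Z_0}\delta_\la$ converge to
the restriction of $h\alpha$ to $[-\frac12,\frac12]$. So the number of elements
of $Z_0$ is asymptotic to a positive multiple of $k$, and all but $o(k)$ of
them have modulus at most $\frac34$. The remaining ones have modulus at most
$d$. The product in \eqref{eq:norm} then tends to zero, a contradiction.
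\end{proof}

Combining Theorem~\ref{th:none} with Proposition~\ref{pr:near}, we obtain the
main result.

\begin{thm}\label{th:main}
For every $d\ge3$ and every $\delta\ge0$ there is a number $k_0$ such that:
\begin{itemize}
\item[(i)]
If $k\ge k_0$, then every graph of maximum degree at most $d$ and diameter at
most $k$ has fewer than $M(d,k)-\delta$ vertices.
\item[(ii)]
If $g\ge k_0$, then every $d$-regular graph of girth at least $g$ has more than
$M'(d,g)+\delta$ vertices.
\end{itemize}
\end{thm}

\begin{rem}
For Moore graphs one has $E=0$, $c=1$ and $R=y$. The proof of
Theorem~\ref{th:none} then becomes an asymptotic form of the classical
comparison of multiplicities. Sections~\ref{sec:commute} and~\ref{sec:atoms}
replace the explicit multiplicity formulas, which are available only when the
spectrum of $E$ is known.
\end{rem}

\subsection{Examples}

The following examples explain the hypotheses and the form of the statements
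above.

\begin{ex}[the condition $d\ge3$]
The cycle of length $2k+1$ has defect and excess 0 for every $k$. For $q=1$ the
density $f$ is constant, and both Proposition~\ref{pr:lower} and
Theorem~\ref{th:none} rely on its being non-constant.
\end{ex}

\begin{ex}[fixed girth]
The incidence graph of a projective plane of order $q$ is $(q+1)$-regular, has
girth 6, and has excess 0. Thus the excess need not tend to infinity when the
degree grows and the girth is fixed.
\end{ex}

\begin{ex}[moving atoms]
In Theorem~\ref{th:pencil} take $E=A$. Then $\nu_t=\delta_t$, $c=1$ and
$R=y-t$. The limit spectral measure of $E$ is $\kappa$, which has no atoms,
although every $\nu_t$ is a single atom. This is why
Section~\ref{sec:atoms} deals with algebraic curves, and not just with
eigenvalues of $E$ of large multiplicity.
\end{ex}

\begin{ex}[the conditions on the entries]
Let $E$ be the spectral projection of $A$ corresponding to the positive
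half-line. It commutes with $A$ and has norm 1. Here $\nu_t=\delta_0$ for $t<0$
and $\nu_t=\delta_1$ for $t>0$, and the moments are not polynomials in $t$. So
the conditions on the entries of $E$ in Theorem~\ref{th:pencil} cannot be
replaced by a bound on its norm.
\end{ex}

\end{document}
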